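\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Attainability of the steady Navier--Stokes flow\\
around a rotating obstacle in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
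\maketitle

\begin{abstract}
A rigid body of arbitrary smooth shape, immersed in a viscous incompressible
fluid in 2D, is spun up from rest to a small angular velocity $\omega$.
We prove that the flow converges to a steady flow in the frame of the body.
This solves Finn's starting problem for rotation in the plane.
The steady flow has infinite energy and the scale-critical decay $|x|^{-1}$.
The leading term of the difference between the two flows is a Lamb--Oseen vortex,
which gives the exact rate $t^{-1/2+1/q}$ in $L^q$ and the logarithmic growth
of the kinetic energy.
We also show that the steady flow attracts all localized perturbations of size up to
$c|\omega|^{-1/2}$.
Earlier stability theorems concern small perturbations and bodies that are
disks or close to disks.
\end{abstract}

\section{Introduction}

Let $D\subset\R^2$ be the exterior of a rigid body with smooth boundary, which
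rotates about the origin with a prescribed angular velocity $\varpi(t)$.
In the frame of the body, the velocity $u$ and the pressure $p$ of the fluid obey
\begin{equation}\label{NS}
\begin{split}
\partial_tu+u\cdot\nabla u&=\Delta u+\varpi(t)\cR u-\nabla p,\qquad \dv u=0,\\
u|_{\partial D}&=\varpi(t)x^\perp,\qquad u\to0\quad\mbox{as }|x|\to\infty,\\
u(\cdot,0)&=u_0,
\end{split}
\end{equation}
where $x^\perp=(-x_2,x_1)$ and $\cR u=x^\perp\cdot\nabla u-u^\perp$.
Suppose that body and fluid are initially at rest, and that $\varpi(t)$ equals a
constant $\omega$ after a finite time.
The starting problem asks whether $u(t)$ tends to a steady solution as $t\to\infty$.

Finn \cite{Fi} asked this for a translating body in 3D. Galdi, Heywood and Shibata
\cite{GHS} answered it for small terminal velocity, and Hishida and Maremonti
\cite{HM} allowed large initial data.
For a rotating body in 3D the problem was one of the motivations for
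Hishida's decay estimates of the generalized Oseen evolution operator
\cite{Hi18,Hi20}, and Takahashi \cite{Ta} solved it with those estimates.
It is pointed out in \cite{Hi20} that the method does not work in 2D, where the
linear decay was unknown even for constant rotation.
The planar starting problem is described as open in the recent paper \cite{Pa}.

The steady problem in the plane is better understood.
Hishida \cite{Hi16} found that rotation removes the Stokes paradox.
Higaki, Maekawa and Nakahara \cite{HMN} constructed steady flows $V$ for small
$|\omega|$ and showed that $V\sim\beta x^\perp/|x|^2$ at infinity, where
$4\pi\beta$ is the torque; see also \cite{HK}.
They posed the stability of these flows as an open problem.
Since Hardy's inequality fails in 2D, the form $\int(w\cdot\nabla V)\cdot w$ is
not bounded by the Dirichlet integral of $w$, however small $\beta\ne0$ is;
compare \cite{Gu}.
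Maekawa \cite{Ma} proved stability under small $L^2$ perturbations when the body is
a disk, and Higaki \cite{Hg} treated domains close to the exterior of a disk.
The starting problem has a further difficulty.
The flow started from rest has finite energy and $V$ does not, so
$u(t)-V$ never belongs to $L^2$.

The purpose of this paper is to solve the starting problem for every smooth body
and small $|\omega|$. Theorem \ref{start} shows that
\[
u(t)=V-\beta\Theta(t)+O(t^{-\kappa})\quad\mbox{in }H^1(D),\qquad
\Theta(x,t)=\frac{x^\perp}{|x|^2}\big(1-e^{-|x|^2/4t}\big),
\]
where $\kappa<1/2$ may be chosen in advance.
Thus a Lamb--Oseen vortex cancels the circulation of $V$ at infinity and spreads out
by diffusion. Neither the initial velocity nor the angular velocity during the
starting phase has to be small.
Theorem \ref{stab} gives a basin of attraction for $V$ whose radius tends to
infinity as $\omega\to0$.

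The main step is a resolvent estimate for the linearization at $V$.
Only the angular modes $\pm1$ escape Hardy's inequality, and they cause trouble only
when the spectral parameter is exponentially close to $\pm i\omega$.
There we solve for the critical mode outside a circle by means of Bessel functions of
order $\sqrt{1+i\beta}$, as was done for the disk in \cite{Ma,Hg}.
The integral of $K_\mu$ in Lemma \ref{den}, and the study of its zeros, come from
those papers.
The new point is that, up to a small error, a body of arbitrary shape acts on the
critical mode through one \emph{real} constant $Z$.
A real constant only shifts the logarithm of the length scale, so it cannot
create an unstable eigenvalue.
The resulting estimate loses a factor $|\omega|^{-1/2}$, while the vortex
$\beta\Theta$ has size $|\omega|$. This allows us to treat the vortex as a perturbation,
although it is scale-critical.
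Subtracting a truncated Lamb--Oseen vortex is a device from the work on obstacles at
rest \cite{IKL,GM}.
The semigroup is not analytic, and we pass from the resolvent to decay in time by
Plancherel's theorem and a fractional Hardy inequality in the spectral parameter.

The results are stated in Section \ref{results}, and Section \ref{prelim}
collects the tools. The steady flow is constructed in Section \ref{steady}.
Sections \ref{resolvent} and \ref{linear} deal with the resolvent and the linearized
evolution. The main theorems are proved in Section \ref{final}.

\section{Results}\label{results}

We choose the unit of length so that the body $\mathcal O=\R^2\setminus D$, a compact
set with nonempty interior, lies in $B_{1/2}$. Here $B_R=\{|x|<R\}$.
We write $(r,\theta)$ for polar coordinates and $\jx=(1+r^2)^{1/2}$.
Velocity fields are extended to $\mathcal O$ by the rigid motion, and perturbations
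by zero. The norm of $L^q(\R^2)$ is $\|\cdot\|_q$. We abbreviate
$\|\cdot\|=\|\cdot\|_2$ and $\|\cdot\|_{G}=\|\cdot\|_{L^2(G)}$ for a set $G$.
The inner product $(\cdot,\cdot)$ of $L^2$ is linear in the first argument. Set
\[
\cH=\{w\in H^1(\R^2)^2;\ \dv w=0,\ w=0\mbox{ on }\mathcal O\},
\]
and let $L^2_\sigma$ be its closure in $L^2$.
Initial perturbations are taken from the space $X$ of those $v\in L^2_\sigma$ for which
\[
\|v\|_X=\|v\|+\sup\{|(v,\phi)|;\ \phi\in\cH,\ \|\nabla\phi\|\le1\}
\]
is finite. By the logarithmic Hardy inequality, $X$ contains the projection onto
$L^2_\sigma$ of every field $v$ with $\jx\log(1+\jx)\,v\in L^2$.

Fix a smooth radial function $\chi$ with $0\le\chi\le1$, $\chi=0$ on $B_{1/2}$ and
$\chi=1$ outside $B_1$, and put
\[
E=(1-\chi)x^\perp,\qquad H=\chi\,\frac{x^\perp}{|x|^2}.
\]
A solution of \eqref{NS} means a weak solution of the form
$u=\varpi E+\beta_0H+v$, where $\beta_0$ is a constant and $v$ belongs to the
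energy class $L^\infty(0,T;L^2_\sigma)\cap L^2(0,T;\cH)$ for every $T$.
All equations are tested with compactly supported fields in $\cH$.
Such a solution exists and is unique, see Lemma \ref{wp}.

Steady flows with a circular far field were found in \cite{HMN}. We need the following
bounds, for which we give a short independent construction.

\begin{proposition}\label{V}
Let $1/2<\gamma<1$. There are constants $\omega_1,C>0$, depending on $D$ and $\gamma$,
such that for $0<|\omega|\le\omega_1$ problem \eqref{NS} with $\varpi=\omega$ has a
steady solution $V=\beta H+W$ with
\begin{equation}\label{Vest}
C^{-1}\le\beta/\omega\le C,\qquad \|\nabla W\|\le C|\omega|,\qquad
\|\jx^\gamma W\|+\|W-\omega E\|_X\le C.
\end{equation}
\end{proposition}

Our main result is the next theorem. The starting problem is the case
$\varpi(0)=0$, $v_0=0$.

\begin{theorem}\label{start}
Let $0<\kappa<1/2$ and $m>0$. There is $\omega_*=\omega_*(D,\kappa,m)>0$ with the
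following property. Let $0<|\omega|\le\omega_*$, let $\varpi$ be Lipschitz continuous with
\[
|\varpi|+|\varpi'|\le m,\qquad \varpi(t)=\omega\quad\mbox{for }t\ge m,
\]
and let $u_0=\varpi(0)E+v_0$ with $\|v_0\|_X\le m$.
Then the solution of \eqref{NS} satisfies, as $t\to\infty$,
\begin{equation}\label{main}
\|u(t)-V+\beta\Theta(t)\|_{H^1(D)}=O(t^{-\kappa}).
\end{equation}
In particular $\|\nabla(u(t)-V)\|=O(t^{-\kappa})$, and $u(t)\to V$ in $L^q$ for
every $q\in(2,\infty)$. Moreover,
\begin{gather}
\lim_{t\to\infty}t^{1/2-1/q}\|u(t)-V\|_q=|\beta|\,\|\Theta(1)\|_q>0
\qquad\Big(2<q<\frac2{1-2\kappa}\Big),\label{rate}\\
\|u(t)\|^2=\pi\beta^2\log t+O(1).\label{energy}
\end{gather}
\end{theorem}

It is deduced from a stability theorem in which the perturbation may be large and may
carry circulation.

\begin{theorem}\label{stab}
Let $0<\kappa<1/2$. There are $\omega_0,c_*>0$, depending on $D$ and $\kappa$, with the
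following property. Let $\varpi=\omega$ be constant, $0<|\omega|\le\omega_0$, and let
\[
u_0=V+\alpha H+w_0,\qquad |\alpha|\le c_*|\omega|^{1/2},\qquad
\|w_0\|_X\le c_*|\omega|^{-1/2}.
\]
Then $\|u(t)-V-\alpha\Theta(t)\|_{H^1(D)}=O(t^{-\kappa})$ as $t\to\infty$.
\end{theorem}

With no restriction on the data, we obtain convergence in the mean up to an
exponentially small error.

\begin{theorem}\label{all}
There are $\omega_2,c>0$, depending only on $D$, such that the following holds.
Let $0<|\omega|\le\omega_2$, let $\varpi$ be any Lipschitz function that equals $\omega$
for large $t$, and let $u_0\in\varpi(0)E+L^2_\sigma$. Then
\[
\limsup_{T\to\infty}\frac1T\int_0^T\|\nabla(u(t)-V)\|^2\,dt\le e^{-c/|\omega|}.
\]
\end{theorem}

\begin{remark}\rm
The proofs use no property of the steady solution other than \eqref{Vest}.
Hence, for small $|\omega|$, only one steady solution satisfies \eqref{Vest}, namely the
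limit of the flow started from rest.
\end{remark}

\begin{remark}\rm
We do not prove that, for a fixed $\omega$, every flow of finite energy converges to $V$.
Theorem \ref{all} is all we obtain in that direction.
Nor do we prove a planar version of the $L^q$-$L^r$ estimates of \cite{Hi20} for general
rigid motions.
In contrast to Theorem \ref{stab}, the small perturbations in \cite{Ma,Hg} need not be
localized.
\end{remark}

In the proofs, $|\omega|$ is always assumed to be small enough.
The constants $C,c>0$ depend only on $D$ and on fixed exponents.
The letter $\eps$ denotes any positive quantity that depends in addition only on
$\omega$ and tends to zero as $\omega\to0$. It may change from line to line.

\section{Preliminaries}\label{prelim}

Rotations act on scalar, vector and tensor fields, and $\cR$ generates this action on
vector fields. We write $w=\sum_{n\in\mathbb Z}w_n$ for the corresponding decomposition
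into angular modes, so that $\cR w_n=inw_n$.
If $w=\nabla^\perp\psi$, then $w_n=\nabla^\perp\psi_n$, where $\psi_n$ is the part of
$\psi$ proportional to $e^{in\theta}$.
The decomposition commutes with $\nabla$ and $\dv$, and it is orthogonal in $L^2$ with
any radial weight. Since elements of $\cH$ vanish on $\mathcal O$,
\begin{equation}\label{poinc}
\|w\|_{H^1(B_R)}\le C_R\|\nabla w\|_{B_R}\qquad(w\in\cH,\ R\ge1).
\end{equation}

We use two cut-off operators on solenoidal fields $w=\nabla^\perp\psi$. Both commute
with rotations. The first is $\cC w=\nabla^\perp(\chi(x/2)\psi)$, where $\psi$ has mean
zero on $B_2$. It vanishes on $B_1$ and equals $w$ outside $B_2$, and
\begin{equation}\label{cut}
\|w-\cC w\|_{H^j}\le C\|w\|_{H^j(B_2)}\qquad(j=0,1).
\end{equation}
The second is $\cJ_Rw=\nabla^\perp(\eta_R\psi)$, where $\eta_R=1-\chi(x/R)$ and $\psi$ has
mean zero on $B_R\setminus B_{R/2}$. For $w\in H^1$ we have, as $R\to\infty$,
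\begin{equation}\label{JR}
\cJ_Rw\to w\quad\mbox{in }H^1,\qquad
\re(\cR w,\cJ_Rw)=-\re\int\eta_R'\,\partial_r\psi\,\overline{\partial_\theta\psi}\,dx\to0 .
\end{equation}

The Cartesian components of $w_n$ contain only the angular frequencies $n\pm1$. Hence
\begin{equation}\label{hardy}
\|w_n/r\|\le\|\nabla w_n\|\qquad(n\ne\pm1).
\end{equation}
For every $w\in H^1$, integration along rays gives
\begin{equation}\label{circle}
\int_0^{2\pi}|w(r,\theta)|^2d\theta\le C\log(2r)\,\big(\|\nabla w\|^2+\|w\|_{B_1}^2\big)
\qquad(r\ge1),
\end{equation}
and therefore
\begin{equation}\label{loghardy}
\|w/\jx\|\le C\log L\,\big(\|\nabla w\|+\|w\|_{B_1}\big)+L^{-1}\|w\|\qquad(L\ge2).
\end{equation}

Let $\re\lambda\ge0$, $\lambda\ne0$, and let the solenoidal field $v\in H^1(\R^2)$ solve
$(\lambda-\Delta)v+\nabla p=f+\dv F$ in $\R^2$. The weighted Mikhlin theorem \cite{KW} yields
\begin{equation}\label{whole}
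\|\varrho\nabla v\|+|\lambda|^{1/2}\|\varrho v\|
\le C\big(\|\varrho F\|+|\lambda|^{-1/2}\|\varrho f\|\big)
\end{equation}
whenever $\varrho^2$ is a Muckenhoupt $A_2$ weight, with $C$ depending only on its $A_2$
constant. For fixed $\gamma\in[0,1)$ this applies to $\varrho=\min(\jx,L)^\gamma$,
uniformly in $L\in[1,\infty]$.

We next record the standard theory on finite time intervals.

\begin{lemma}\label{wp}
Let $\varpi$ be bounded and Lipschitz, let $U(t)$ be solenoidal with
$\sup_t(\|U\|_4+\|\nabla U\|)<\infty$, and let $j\in\{0,1\}$.
For $v(0)\in L^2_\sigma$ and $f,F\in L^2_{loc}([0,\infty);L^2)$, the problem
\[
\partial_tv-\Delta v-\varpi\cR v+\dv(U\otimes v+v\otimes U+j\,v\otimes v)+\nabla p=f+\dv F
\]
has a unique solution in the energy class. It is continuous in $L^2$ and satisfies the energy
equality, to which $\cR v$ and $v\otimes v$ do not contribute. If $F=0$ and $t\ge1$, then
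\begin{equation}\label{smooth}
\|v(t)\|_{H^1}\le C'\big(\|v(t-1)\|+\|f\|_{L^2(t-1,t;L^2)}\big)
\end{equation}
whenever the bracket is at most $1$, with $C'$ independent of $t$.
\end{lemma}

\begin{proof}
We use the change of variables of \cite{IW,CT}. Put $Y=\chi x^\perp$ and
$[Y,v]=Y\cdot\nabla v-v\cdot\nabla Y$, so that $\cR v=[Y,v]+[E,v]$.
Push $v$ forward by the map that rotates $x$ through the angle $\chi(x)\int_{t_0}^t\varpi$.
This map preserves area, is the identity near $\mathcal O$, and is an isometry outside $B_1$.
It turns $\partial_t-\varpi[Y,\cdot\,]$ into $\partial_t$.
We obtain a Navier--Stokes system in $D$ for a metric that is Euclidean outside a fixed
annulus, with no unbounded coefficient. The metric and its derivatives are bounded on
$[t_0,t_0+1]$, uniformly in $t_0$.
Existence, uniqueness, the energy equality and \eqref{smooth} now follow from the classical
2D energy and $H^1$ estimates \cite[Chapter III]{Te}.
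In the energy equality the two brackets contribute
$\varpi(v\cdot\nabla(Y+E),v)=\varpi(v^\perp,v)=0$.
\end{proof}

\begin{lemma}\label{Xprop}
If $v$ is in the energy class and $\partial_tv-\varpi\cR v+\nabla p=\dv F$, then
\[
\|v(t)\|_X\le C\Big(\|v(t)\|+\|v(0)\|_X+\int_0^t\|F\|\,ds\Big).
\]
\end{lemma}

\begin{proof}
Let $\phi\in\cH$ be smooth with compact support. By \eqref{poinc} and \eqref{cut},
$|(v(t),\phi-\cC\phi)|\le C\|v(t)\|\|\nabla\phi\|$.
Let $\Phi$ solve $\partial_s\Phi=\varpi\cR\Phi$ with $\Phi(t)=\cC\phi$.
Each $\Phi(s)$ is a rotation of $\cC\phi$, so it belongs to $\cH$ and
$\|\nabla\Phi(s)\|\le C\|\nabla\phi\|$. Finally,
$(v(t),\cC\phi)=(v(0),\Phi(0))-\int_0^t(F,\nabla\Phi)\,ds$.
\end{proof}

\section{Steady problem}\label{steady}

\begin{proof}[Proof of Proposition \ref{V}]
We look for $V=\omega E+v$ such that
\begin{equation}\label{weakV}
(\nabla V,\nabla\phi)-\omega(\cR V,\phi)=(V\otimes V,\nabla\phi).
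\end{equation}
First let $v$ and $\phi$ range over the fields in $\cH$ that vanish outside $B_R$, $R>2$.
The choice $\phi=v$ gives $\|\nabla v\|^2\le C|\omega|(\|\nabla v\|+\|\nabla v\|^2)$.
So the Galerkin method provides a solution with $\|\nabla V\|\le C|\omega|$.
Write $V=V_0+\widetilde V$, where $V_0=h(r)e_\theta$ is the mode zero.
Then $\|V_0\|_\infty^2\le2\int|hh'|\,dr\le C\omega^2$.
By Ladyzhenskaya's inequality, $F=V\otimes V-V_0\otimes V_0$ satisfies
$\|F\|\le C|\omega|\|\widetilde V\|$.
Use $\sum_{n\ne0}(in)^{-1}\cC\phi_n$ as a test function in \eqref{weakV}.
The rotation term becomes $\omega(\widetilde V,\cC\phi)$, and $V_0\otimes V_0$ drops out.
With \eqref{cut} we get
\begin{equation}\label{Vdual}
|(\widetilde V,\phi)|\le C(1+\|\widetilde V\|)\|\nabla\phi\|.
\end{equation}
The choice $\phi=v$ gives $\|\widetilde V\|^2\le C|\omega|$.
Letting $R\to\infty$ along a subsequence, we obtain a solution in $D$ with the same bounds.

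We turn to the weighted estimate. Let $\phi$ be a solenoidal test field on $\R^2$ with
$\phi_0=0$. The expression
$(\nabla\widetilde V-F,\nabla\phi)-\omega(\cR\widetilde V,\phi)$
vanishes when $\phi$ is replaced by $\cC\phi$. It is therefore bounded by
$C|\omega|\|\phi\|_{H^1(B_2)}$, and it is represented by $f'+\dv F'$ with $f',F'$ supported in
$\overline{B_2}$ and $\|f'\|+\|F'\|\le C|\omega|$.
Apply \eqref{whole} to $V_n$ with $\lambda=-in\omega$ and $\varrho=\min(\jx,L)^\gamma$,
$L<\infty$, and sum the squares over $n\ne0$:
\[
J:=\|\varrho\nabla\widetilde V\|+|\omega|^{1/2}\|\varrho\widetilde V\|
\le C|\omega|^{1/2}+C\|\varrho F\|.
\]
Since $\|\widetilde V\|_4\le C|\omega|^{3/4}$ and $|\nabla\varrho|\le\varrho$,
\[
\|\varrho F\|\le2\|V_0\|_\infty\|\varrho\widetilde V\|
+\|\widetilde V\|_4\|\varrho\widetilde V\|_4\le C|\omega|^{1/4}J.
\]
We absorb this term and let $L\to\infty$. The result is $\|\jx^\gamma\widetilde V\|\le C$.

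For the mode zero, let $q(r)$ be the mean of $\widetilde V_r\widetilde V_\theta$ over $|x|=r$.
If $\phi=\eta(r)x^\perp$ has compact support, then $(\cR V,\phi)=0$ and
\begin{equation}\label{torque}
(\nabla V-V\otimes V,\nabla\phi)=2\pi\int_0^\infty\big(r^3(h/r)'-r^2q\big)\eta'\,dr.
\end{equation}
Hence $r^3(h/r)'-r^2q$ is constant for $r>1/2$. Call this constant $-2\beta$.
Since $h$ is bounded,
\[
h(r)=\frac\beta r-r\int_r^\infty q(\rho)\,\frac{d\rho}\rho .
\]
At $r=1$ this gives $|\beta|\le C|\omega|$. For $r\ge1$ it gives
$|h-\beta/r|\le Cr^{-1-2\gamma}$.
Thus $W=V-\beta H$ satisfies $\|\nabla W\|\le C|\omega|$ and $\|\jx^\gamma W\|\le C$.
The mode zero of $W-\omega E$ has a stream function bounded by $C\jx^{-2\gamma}\in L^2$.
Together with \eqref{Vdual}, this yields $\|W-\omega E\|_X\le C$.

Finally, test \eqref{weakV} with $\cJ_RW+\beta\eta_RH-\omega\eta_Rx^\perp\in\cH$ and let
$R\to\infty$. By \eqref{JR} and \eqref{torque}, $4\pi\beta\omega=\|\nabla V\|^2$.
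The right side is at least $2|\mathcal O|\omega^2$, because $V=\omega x^\perp$ on
$\mathcal O$. This proves the lower bound for $\beta/\omega$.
\end{proof}

From now on $\delta=1/16$. The next lemma says that $W$ is a small perturbation of short range.

\begin{lemma}\label{Wlem}
For $w\in\cH$ we have $\|\jx^\delta W\otimes w\|\le\eps\|\jx^{-\delta}\nabla w\|$.
\end{lemma}

\begin{proof}
Let $\|\jx^{-\delta}\nabla w\|=1$. By \eqref{poinc} and the Poincar\'e inequality on adjacent
annuli, the mean of $w$ over $\{2^j<r<2^{j+1}\}$ is $O(2^{j\delta})$.
By Sobolev's inequality, the $L^{32}$ norm of $w$ on this annulus is $O(2^{j/8})$.
Hence $\|\jx^{-3/16}w\|_{32}\le C$. On the other hand, \eqref{Vest} and the
Gagliardo--Nirenberg inequality give
\[
\|\jx^{1/4}W\|_{32/15}\le\|\jx^{1/2}W\|^{1/2}\|W\|_{16/7}^{1/2}\le C|\omega|^{1/16}.
\]
H\"older's inequality completes the proof.
\end{proof}

\section{Resolvent problem}\label{resolvent}

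Set $\cL w=-\Delta w-\omega\cR w+\dv(V\otimes w+w\otimes V)$.
For $\re\lambda>0$ we consider complex solutions $w\in\cH$ of
\begin{equation}\label{res}
\lambda w+\cL w+\nabla p=f+\dv F\quad\mbox{in }D,\qquad f,F\in L^2 .
\end{equation}
We put
\[
\lambda_n=\lambda-in\omega,\qquad d_n=\min(|\lambda_n|,|\omega|),\qquad d=\min_nd_n,
\]
\[
\|w\|_\lambda^2=\|\nabla w\|^2+\sum_nd_n\|w_n\|^2,\qquad \cF=\|F\|+d^{-1/2}\|f\|.
\]

\begin{proposition}\label{resprop}
Every solution $w\in\cH$ of \eqref{res} satisfies
\begin{align}
d^{1/2}\|w\|&\le C|\omega|^{-1/2}\cF,\label{R1}\\
\|\nabla w\|+d^{1/2}\|w\|&\le C\log(1/d)\,\cF.\label{R2}
\end{align}
There is $c_1>0$ such that the logarithm in \eqref{R2} can be omitted when
$d\ge e^{-c_1/|\omega|}$.
\end{proposition}

We describe the mode one in the variable $s=\log r$. Write
$w_1=\nabla^\perp(re^{i\theta}g(s))$ and set
\[
a=a[w]=g+\tfrac12g',\qquad b=b[w]=a'.
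\]
Then $a(s)$ is a linear combination of the components of the mean of $w$ over the circle
$r=e^s$. The vorticity of $w_1$ is $\zeta_1=2b\,e^{i\theta}/r$, and
\begin{equation}\label{ab}
\|w_1\|^2=8\pi\int_\R e^{2s}|a|^2ds,\qquad
\|\nabla w_1\|^2=\|\zeta_1\|^2=8\pi\int_\R|b|^2ds .
\end{equation}
We have $|\nabla w_1|\le C(|b|+|g'|)/r$ and $g'(s)=2\int_{-\infty}^se^{2(t-s)}b(t)\,dt$.
Young's inequality therefore gives
\begin{equation}\label{causal}
\|\varrho\nabla w_1\|\le C\|\varrho\zeta_1\|\quad
\mbox{for every nonincreasing radial weight }\varrho\ge0 .
\end{equation}

\subsection{Estimates near the obstacle}

For $w\in\cH$ put
\begin{gather*}
\ell_w(\phi)=((\lambda-\omega\cR)w,\phi)+(\nabla w,\nabla\phi),\\
N(w)=\|w-w_1\|_\lambda+\|w\|_{H^1(B_2)}.
\end{gather*}
Let $\cH_c$ be the set of compactly supported fields in $\cH$, and let
$\cH_c'$ be the set of those $\phi\in\cH_c$ with $\phi_1=0$ outside $B_2$.

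\begin{lemma}\label{en}
\begin{enumerate}
\item If $|\ell_w(\phi)|\le\Lambda\|\phi\|_\lambda$ for all $\phi\in\cH_c$, then
$\|w\|_\lambda\le C\Lambda$.
\item If $|\lambda_1|\le|\omega|$ and $|\ell_w(\phi)|\le\Lambda\|\phi\|_\lambda$ for all
$\phi\in\cH_c'$, then
\[
N(w)\le C\big(\Lambda+\|b[w]\|_{L^2(0,\log2)}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each test function below is first cut off by $\cJ_R$, and we pass to the limit by \eqref{JR}.
For a finite set $I\subset\mathbb Z$ take
$\phi=\sum_{n\in I}(d_n/\overline{\lambda_n})\,\cC w_n$. The coefficients have modulus at
most one, and
\begin{equation}\label{imag}
\re((\lambda-\omega\cR)w,\phi)=\re\sum_{n\in I}d_n(w_n,\cC w_n)
\ge\sum_{n\in I}d_n\|w_n\|^2-C\|w\|_{B_2}^2 .
\end{equation}
In the first case this gives
$\|w\|_\lambda^2\le C\|\nabla w\|^2+C\Lambda\|w\|_\lambda$.
The real part of $\ell_w(w)$ gives $\|\nabla w\|^2\le\Lambda\|w\|_\lambda$, and the first
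assertion follows.

In the second case write $N=N(w)$, $\beta_1=\|b\|_{L^2(0,\log2)}$ and
$N_0=\|\nabla(w-w_1)\|+\|w\|_{H^1(B_2)}$.
By \eqref{imag} with $1\notin I$, we have $N^2\le CN_0^2+C\Lambda N$.
Next take $\phi=w-\cC w_1$, whose mode one equals $w_1$ on $B_1$ and vanishes outside $B_2$.
Then
\begin{gather*}
\re((\lambda-\omega\cR)w,\phi)\ge-C|\omega|N^2,\\
\re(\nabla w,\nabla\phi)=\re(\curl w,\curl\phi)
\ge\|\nabla(w-w_1)\|^2+\|\zeta_1\|_{B_1}^2-C\beta_1N .
\end{gather*}
By \eqref{poinc} and \eqref{causal}, $N_0\le C(\|\nabla(w-w_1)\|+\|\zeta_1\|_{B_2})$.
Hence $N_0^2\le C(\Lambda+\beta_1+|\omega|N)N$, and the second assertion follows.
\end{proof}

Let $\dot\cH\subset H^1_{loc}$ be the completion of $\cH_c$ in the norm $\|\nabla\cdot\|$.
The next lemma defines the constant through which the shape of the body enters.

\begin{lemma}\label{Z}
There is $\Sigma\in\dot\cH$, depending only on $D$, such that
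$(\nabla\Sigma,\nabla\phi)=0$ for all $\phi\in\cH_c'$, $b[\Sigma]=1$ on $(0,\log2)$, and
$Z:=a[\Sigma](0)$ is real.
\end{lemma}

\begin{proof}
By the Riesz theorem there is $\Sigma\in\dot\cH$ with
\[
(\nabla\Sigma,\nabla\phi)=8\pi\,\overline{a[\phi](\log2)}\qquad(\phi\in\dot\cH).
\]
The right side vanishes on $\cH'_c$. Put $y=b[\Sigma]-1_{(0,\log2)}$.
Taking $\phi=\nabla^\perp(re^{i\theta}g(s))$ with $g\in C_0^\infty(0,\infty)$, we find
$\int y\,\overline{(g'+g''/2)}\,ds=0$. Thus $y''=2y'$ on $(0,\infty)$.
Since $y\in L^2$, it vanishes there.
Taking $\phi=\Sigma$, we find $Z+\log2=\|\nabla\Sigma\|^2/8\pi$.
\end{proof}

\subsection{The critical mode away from the obstacle}

Fix $c_0>0$. In this subsection the constants may depend on $c_0$, and we assume
\begin{equation}\label{window}
\lambda_1=\xi^2,\qquad \xi=e^{-S+i\vartheta},\qquad |\vartheta|<\pi/4,\qquad |\beta|S\ge c_0 .
\end{equation}
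Put $\mu=\sqrt{1+i\beta}$, $\nu=\mu-1$ and $\nu_0=\re\nu$, so that
\begin{equation}\label{nu}
\nu_0=\frac{\beta^2}8\big(1+O(\beta^2)\big),\qquad
\im\nu=\frac\beta2\big(1+O(\beta^2)\big).
\end{equation}
We use the following properties of the modified Bessel functions \cite[Chapter 10]{NIST}.
They hold uniformly for $\mu$ near $1$ and $|\arg z|\le\pi/4$:
\begin{equation}\label{bessel}
\begin{split}
&I_\mu(z)=\frac{(z/2)^\mu}{\Gamma(\mu+1)}(1+O(|z|)),\quad
K_\mu(z)=\frac{\Gamma(\mu)}{2(z/2)^\mu}(1+O(|z|))\quad(|z|\le1),\\
&|I_\mu(z)|\le C|z|^{-1/2}e^{\re z},\quad |K_\mu(z)|\le C|z|^{-1/2}e^{-\re z}\quad(|z|\ge1).
\end{split}
\end{equation}
The operator
\[
\mathcal My=-y''+2y'+(i\beta+\xi^2e^{2s})y
\]
has the Green function and the decaying null solution
\[
\cG(s,t)=e^{s-t}I_\mu(\xi e^{\min(s,t)})K_\mu(\xi e^{\max(s,t)}),\qquad
k(s)=\frac{2(\xi/2)^\mu}{\Gamma(\mu)}e^sK_\mu(\xi e^s).
\]
For functions on $(0,\infty)$ put
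\[
|y|_S=\sup_{0<s<S}|y(s)|+\|e^{s-S}y\|_{L^2(S,\infty)} .
\]
By \eqref{bessel}, $k(s)=e^{-\nu s}(1+O(e^{s-S}))$ for $s\le S$, and $|k|_S\le C$.

\begin{lemma}\label{green}
Let $y\in L^2(0,\infty)$ and $\tilde y(s)=-i\beta\int_0^\infty\cG(s,t)y(t)\,dt$. Then
$|\tilde y|_S\le C\|y\|_{L^2}$ and
\begin{equation}\label{cancel}
\Big|\int_0^Sy\,ds+\int_0^\infty\tilde y\,ds\Big|
\le C\int_0^Se^{-\nu_0(S-t)}|y(t)|\,dt+C\|y\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $s_*=\min(s,S)$. Distinguishing whether $s$ and $t$ exceed $S$, we obtain from
\eqref{bessel}
\begin{equation}\label{Gbound}
e^{s-s_*}|\cG(s,t)|\le Ce^{-|s-t|}+C\,1_{\{t<s_*\}}\,e^{-\nu_0(s_*-t)}e^{-(s-s_*)} .
\end{equation}
When both exceed $S$, we use here that $|e^{s-S}-e^{t-S}|\ge e^{|s-t|}-1$.
Since $|\beta|\nu_0^{-1/2}\le C$, the inequalities of Schwarz and Young give the bound for
$|\tilde y|_S$.

If $t>S$, then $\int_0^\infty|\cG(s,t)|\,ds\le Ce^{-(t-S)/2}$ by \eqref{Gbound}.
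If $t\le S$, then $\int_S^\infty|\cG(s,t)|\,ds\le Ce^{-\nu_0(S-t)}$, while
\[
2\mu\,\cG(s,t)=
\begin{cases}
e^{-(\mu+1)(t-s)}(1+O(e^{t-S})),& s<t,\\
e^{-(\mu-1)(s-t)}(1+O(e^{s-S})),& t<s\le S.
\end{cases}
\]
We integrate in $s$ and use $\frac1{2\mu}\big(\frac1{\mu+1}+\frac1{\mu-1}\big)=\frac1{i\beta}$.
This gives
\[
\Big|1-i\beta\int_0^\infty\cG(s,t)\,ds\Big|\le C\big(e^{-\nu_0(S-t)}+e^{-t}\big)
\qquad(0<t\le S).
\]
Now \eqref{cancel} follows from Fubini's theorem.
\end{proof}

\begin{lemma}\label{den}
The real constant $Z$ of Lemma \ref{Z} satisfies
\[
\Big|Z+\int_0^\infty k\,ds\Big|\ge c\min(|\beta|S,|\beta|^{-1}).
\]
\end{lemma}

\begin{proof}
For $|\re\mu|<1$ one has $\int_0^\infty K_\mu(z)\,dz=\pi/(2\cos(\pi\mu/2))$ along the ray
$\arg z=\vartheta$ \cite[\S10.43]{NIST}.
Subtract the integral from $0$ to $\xi$, and integrate the leading term of \eqref{bessel}
explicitly. The resulting identity continues analytically to all $\mu\ne1$ near $1$. It reads
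\[
\int_0^\infty k\,ds=\frac{(\xi/2)^\nu}{\Gamma(\mu)}\int_\xi^\infty K_\mu(z)\,dz
=\frac1\nu-\frac{\pi(\xi/2)^\nu}{2\Gamma(1+\nu)\sin(\pi\nu/2)}+O(|\xi|).
\]
We have $|\xi^\nu|\le C$ and $|\xi|\le C|\beta|$. Also $1+\nu Z=e^{\nu Z}+O(\beta^2)$ and
$1/\Gamma(1+\nu)=e^{\gamma_E\nu}+O(\beta^2)$, where $\gamma_E$ is Euler's constant. Hence
\[
Z+\int_0^\infty k\,ds=\frac{e^{\nu Z}}\nu\,(1-e^{-P})+O(|\beta|),\qquad
P=\nu\,(S+Z+\log2-\gamma_E-i\vartheta).
\]
Put $\varsigma=|\beta|S$. Since $Z$ is real and $|\vartheta|<\pi/4$, \eqref{nu} gives, as
$\omega\to0$,
\[
\re P\ge\frac{|\beta|}8\big((1-o(1))\varsigma-\pi-o(1)\big),\qquad
|\im P|=\frac\varsigma2(1+o(1)).
\]
If $c_0\le\varsigma\le5$, then $\re P=O(|\beta|)$ and $c_0/3\le|\im P|\le3$, so that
$|1-e^{-P}|\ge c$. If $\varsigma\ge5$, then $\re P\ge|\beta|\varsigma/24$, so that
$|1-e^{-P}|\ge c\min(|\beta|\varsigma,1)$. The lemma follows in both cases.
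\end{proof}

\subsection{Proof of Proposition \ref{resprop}}

Suppose first that $|\beta|\log(1/d_{\pm1})\le2c_0$ for both signs.
Use Lemma \ref{Wlem} and \eqref{hardy}, and apply \eqref{loghardy} to $w_{\pm1}$ with
$L=d_{\pm1}^{-1/2}$. This gives $\|V\otimes w\|\le(\eps+Cc_0)\|w\|_\lambda$.
We fix $c_0$ so small that the first part of Lemma \ref{en} yields $\|w\|_\lambda\le C\cF$.
Since $|\beta|\le C|\omega|$, this case includes all $\lambda$ with $d\ge e^{-c_1/|\omega|}$,
for a suitable $c_1>0$.

In the remaining case we may assume \eqref{window}, after complex conjugation if necessary.
Then $d=e^{-2S}\le|\omega|/2$, and $d_n\ge|\omega|/2$ for $n\ne1$. Put
\[
\cN=N(w)+\|\jx^{-\delta}\nabla w\|,\qquad \cE=\cF+\eps\cN .
\]

\emph{Step 1: representation of $b$.}
Let $w^0$ be the solenoidal solution in $\R^2$ of
\[
(\lambda_1-\Delta)w^0+\nabla p^0=\big(f+\dv F-\dv(W\otimes w+w\otimes W)\big)_1,
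\]
and put $a^0=a[w^0]$, $b^0=b[w^0]$. By \eqref{whole}, \eqref{ab} and Lemma \ref{Wlem},
\begin{equation}\label{b0}
\|b^0\|_{L^2}+\|e^{s-S}a^0\|_{L^2}\le C\cE,\qquad\mbox{hence}\quad |a^0(S)|\le C\cE .
\end{equation}
The part of $b^0$ due to $f$ and $F$ has $L^2$ norm at most $C\cF$.
By \eqref{whole} with $\varrho=\jx^\delta$, the part due to $W$ has norm at most
$\eps\cN$ in $L^2(e^{2\delta s}ds)$, and thus also in $L^1(0,\infty)$. Consequently
\begin{equation}\label{b0L1}
\int_0^Se^{-\nu_0(S-t)}|b^0|\,dt\le C\min(S^{1/2},|\beta|^{-1})\cF+\eps\cN .
\end{equation}
For $r>1$ we have $\curl\dv(H\otimes w+w\otimes H)=r^{-2}\partial_\theta\curl w$.
So the mode one of the curl of \eqref{res} reads $\mathcal M(b-b^0)=-i\beta b^0$ for $s>0$.
The null solutions of $\mathcal M$ in $L^2(0,\infty)$ are the multiples of $k$. Therefore
\begin{equation}\label{rep}
b=b^0+\tilde b^0+Ak\quad(s>0),\qquad |\tilde b^0|_S\le C\cE,
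\end{equation}
for some $A\in\mathbb C$, where $\tilde b^0$ is given by Lemma \ref{green}.

\emph{Step 2: the relation imposed by the obstacle.}
Multiplication by $H$ preserves the modes. By \eqref{hardy} and by \eqref{loghardy} with
$L=|\omega|^{-1/2}$, we have
$\|H\otimes(w-w_1)\|\le C\log(1/|\omega|)N(w)$. With Lemma \ref{Wlem} it follows that
\[
|\ell_w(\phi)|\le C\cE\|\phi\|_\lambda\qquad(\phi\in\cH_c').
\]
The second part of Lemma \ref{en}, together with \eqref{causal} and \eqref{rep}, gives
$\cN\le C(\cE+|A|)$. Thus
\begin{equation}\label{NA}
\cN\le C(\cF+|A|),\qquad \cE\le C\cF+\eps|A| .
\end{equation}
Given $\eta>0$, choose $\Sigma_\eta\in\cH_c$ with $\|\nabla(\Sigma_\eta-\Sigma)\|\le\eta$,
and put $v=w-A\Sigma_\eta$. We have $|\lambda|\le2|\omega|$, and $k=1+O(|\beta|)$ on
$(0,\log2)$. By Lemma \ref{Z}, for $\phi\in\cH_c'$,
\begin{gather*}
|\ell_v(\phi)|\le\big(C\cE+(\eta+C_\eta|\omega|)|A|\big)\|\phi\|_\lambda,\\
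\|b[v]\|_{L^2(0,\log2)}\le C\cE+C(\eta+|\omega|)|A| .
\end{gather*}
Apply the second part of Lemma \ref{en} to $v$, and note that $|a[v](0)|\le CN(v)$.
We let $\eta$ tend to zero with $\omega$ so slowly that $C_\eta|\omega|\to0$. This gives
\begin{equation}\label{inner}
|a(0)-AZ|\le C\cF+\eps|A| .
\end{equation}

\emph{Step 3: the relation imposed at infinity.}
Since $e^s(a-a^0)\in L^2$, \eqref{rep} implies
\begin{equation}\label{aa0}
a(s)-a^0(s)=-\int_s^\infty(\tilde b^0+Ak)\,dt\qquad(s\ge0).
\end{equation}
Take $s=0$ and write $a^0(0)=a^0(S)-\int_0^Sb^0\,ds$.
By \eqref{cancel}, \eqref{b0}, \eqref{b0L1} and \eqref{NA},
\[
\Big|a(0)+A\int_0^\infty k\,ds\Big|\le C\min(S^{1/2},|\beta|^{-1})\cF+\eps|A| .
\]
Combine this with \eqref{inner} and use Lemma \ref{den}. The lower bound in that lemma is at
least a fixed positive constant, so $\eps|A|$ can be absorbed. As $S\ge c_0/|\beta|$, we obtain
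\[
|A|\le C\,\frac{\min(S^{1/2},|\beta|^{-1})}{\min(|\beta|S,|\beta|^{-1})}\,\cF
\le C|\beta|^{-1/2}\cF .
\]

By \eqref{NA}, the quantities $\cN$, $\cE$ and $|\tilde b^0+Ak|_S$ obey the same bound.
From \eqref{ab} and \eqref{rep} we get $\|\nabla w\|\le CS^{1/2}|\beta|^{-1/2}\cF$.
From \eqref{ab}, \eqref{b0} and Young's inequality in \eqref{aa0} we get
$d^{1/2}\|w\|\le C|\beta|^{-1/2}\cF$.
Since $|\beta|\ge c|\omega|$ and $|\beta|^{-1}\le CS$, this proves \eqref{R1} and \eqref{R2}.
\hfill$\Box$

\section{Linearized evolution}\label{linear}

Let $0<\kappa<\kappa'<1/2$. We put $\tau=t+|\omega|^{-1}$ and
\[
\|F\|_{(T)}=\|F\|_{L^2(0,T;L^2)},\qquad [z]_T=\|\tau^{\kappa-1/2}z\|_{(T)},\qquad
T_0=e^{c_1/|\omega|}.
\]
We are free to decrease $c_1$.

\begin{proposition}\label{lin}
Let $z$ be the solution in the energy class of
\[
\partial_tz+\cL z+\nabla p=f+\dv F,\qquad z(0)=0 .
\]
If $T\ge|\omega|^{-1}$, then
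\begin{equation}\label{L0}
\|\nabla z\|_{(T)}\le C\log T\,\big(\|F\|_{(T)}+T^{1/2}\|f\|_{(T)}\big).
\end{equation}
If $f=0$, then
\begin{align}
[z]_T&\le C|\omega|^{-1/2}\|\tau^\kappa F\|_{(T)}&&(T>0),\label{L1}\\
[z]_T&\le C\|\tau^{\kappa'}F\|_{(T)}&&(T>0),\label{L2}\\
[z]_T&\le C\|\tau^\kappa F\|_{(T)}&&(0<T\le T_0).\label{L3}
\end{align}
\end{proposition}

\begin{proof}
We may assume that $f$ and $F$ vanish for $t>T$.
Let $\sigma_0$ be the infimum of those $\sigma>0$ for which
$e^{-\sigma t}z\in L^2(0,\infty;H^1)$. It is finite by the energy equality.
For $\re\lambda>\sigma_0$ the Laplace transform $\hat z(\lambda)$ solves \eqref{res}
with data $\hat f$, $\hat F$.

We claim that $\sigma_0=0$. Otherwise $d\ge\min(\sigma_0,|\omega|)>0$ in this half plane.
The field $t^jz$ solves the same equation with right side $jt^{j-1}z+t^j(f+\dv F)$.
By \eqref{R2} and Plancherel's theorem, the norms
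$m_j=\|e^{-\sigma t}t^jz\|_{L^2(0,\infty;H^1)}$ satisfy $m_0\le C'$ and
$m_j\le C'(jm_{j-1}+T^j)$, where $C'$ is independent of $j$ and of $\sigma>\sigma_0$.
Hence $m_j\le K^{j+1}j!$ for some $K$ independent of $j$ and $\sigma$.
Summing the exponential series, we see that $e^{t/2K}e^{-\sigma t}z\in L^2(0,\infty;H^1)$.
For $\sigma$ near $\sigma_0$ this is a contradiction.

We can therefore work on the line $\lambda=1/T+iy$, where $d\ge\min(1/T,|\omega|)$.
Then \eqref{L0} follows from \eqref{R2} and Plancherel's theorem.

For the other estimates let $0<p<1/2$. The fractional Hardy inequality
\cite[Theorem 1.4.4.4]{Gr} states that
$\int_I|y|^{-2p}|g|^2dy\le C\|g\|_{H^p(I)}^2$ for $I=(-1/2,1/2)$.
It extends to functions with values in a Hilbert space by expansion in a basis.
Rescale it to the intervals of length $|\omega|$ centered at the points of $\omega\mathbb Z$,
and sum the squared Gagliardo norms. Since $d\ge\operatorname{dist}(y,\omega\mathbb Z)$,
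we find, for $g$ supported in $t\ge0$ with Fourier transform $\check g$,
\[
\int_\R d^{-2p}\|\check g(y)\|^2dy\le C\int_0^\infty\tau^{2p}\|g\|^2dt .
\]
By duality,
\[
\int_0^\infty\tau^{-2p}\|g\|^2dt\le C\int_\R d^{2p}\|\check g(y)\|^2dy .
\]
The second inequality, with $g=e^{-t/T}z$ and $p=1/2-\kappa$, gives
\[
[z]_T^2\le C\int_\R d^{-2\kappa}\,d\,\|\hat z(1/T+iy)\|^2dy .
\]
We insert Proposition \ref{resprop} and apply the first inequality to $g=e^{-t/T}F$.
With $p=\kappa$ this gives \eqref{L1} and \eqref{L3}.
With $p=\kappa'$ and $\log(1/d)\le Cd^{\kappa-\kappa'}$ it gives \eqref{L2}.
\end{proof}

\section{Proof of the main theorems}\label{final}

\begin{proof}[Proof of Theorem \ref{stab}]
Since $\kappa<1/2$ is arbitrary, it suffices to obtain the rate $t^{-\kappa}$ up to a power of
$\log t$. Fix $\kappa'$ and $\gamma$ with
\[
\kappa<\kappa'<\min(1/2,\,3\kappa/2),\qquad \max(1/2,\,2\kappa')<\gamma<1 .
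\]

\emph{Step 1: the equation of the perturbation.}
Put $\Xi(x,t)=\chi(x)\Theta(x,\tau)$ and $w=u-V-\alpha\Xi$. Then
$w(0)=w_0+\alpha He^{-|\omega|r^2/4}$.
The field $He^{-|\omega|r^2/4}$ and its decaying stream function have $L^2$ norms at most
$C|\omega|^{-1/2}$. Assuming $c_*\le1$, we thus have
\[
M:=1+\|w(0)\|_X\le C+c_*|\omega|^{-1/2}.
\]
The fields $H$ and $\Xi$ are circular. Hence $\cR\Xi=0$, and
$\dv(H\otimes\Xi+\Xi\otimes H)$ and $\dv(\Xi\otimes\Xi)$ are gradients. Therefore
\begin{equation}\label{w}
\partial_tw+\cL w+\nabla p=\dv\big(G-\alpha(\Xi\otimes w+w\otimes\Xi)-w\otimes w\big),
\end{equation}
where $\dv G=-\alpha(\partial_t-\Delta)\Xi-\alpha\dv(W\otimes\Xi+\Xi\otimes W)$.
Since $\Theta$ solves the heat equation, $(\partial_t-\Delta)\Xi$ is a circular field of size
$O(1/\tau)$ supported in $\overline{B_1}$. It has a stream function with the same size and support.
Also $|\Xi|\le C\min(\tau^{-1/2},r^\gamma\tau^{-(1+\gamma)/2})$ and $|\nabla\Xi|\le C/\tau$.
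By \eqref{Vest} we can choose $G$ such that
\begin{equation}\label{G}
\|G\|\le C\tau^{-(1+\gamma)/2},\qquad \|\dv G\|\le C\tau^{-1/2}.
\end{equation}

In the energy equality for \eqref{w} we use $\alpha^2\le|\omega|$, Lemma \ref{Wlem}, and
\eqref{loghardy} with $L=\tau^{1/2}$. This gives
\begin{equation}\label{E}
\frac d{dt}\|w\|^2+\big(1-C_1|\omega|\log\tau\big)\|\nabla w\|^2
\le C|\omega|\tau^{-1}\|w\|^2+C\tau^{-1-\gamma}.
\end{equation}
Decrease $c_1$ so that $C_1|\omega|\log\tau\le1/2$ for $t\le T_0$. Then
\begin{equation}\label{E0}
\sup_{t\le T_0}\|w\|^2+\|\nabla w\|_{(T_0)}^2\le CM^2 .
\end{equation}
By Lemma \ref{Xprop} and the inequality $\|w\otimes w\|\le C\|w\|\|\nabla w\|$, we have
$\|w(t)\|_X\le CM^2$ for $t\le1$.

Let $\rho(t)=\min(t,1)$ and $z=\rho w$. Then $z(0)=0$ and $[w]_T\le[z]_T+CM$.
The equation for $z$ has the right side of \eqref{w} multiplied by $\rho$, and the additional
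term $\rho'w$. As a functional on $\cH$, this term equals $\dv F_0$ with
$\|F_0\|\le CM^2$ for $t\le1$ and $F_0=0$ for $t>1$. Hence
\begin{equation}\label{data}
\|\tau^{\kappa'}(F_0+\rho G)\|_{(T)}\le C|\omega|^{-1/2}M^2,\qquad
\|\tau^\kappa\,\Xi\otimes w\|_{(T)}\le C[w]_T .
\end{equation}

\emph{Step 2: decay up to time $T_0$.}
Let $T\le T_0$. By \eqref{L3} and \eqref{data}, after absorbing $C\alpha^2[w]_T^2$,
\[
[w]_T^2\le C|\omega|^{-1}M^4+C\int_0^T\tau^{2\kappa}\|w\|^2\|\nabla w\|^2dt .
\]
Multiplying \eqref{E} by $\tau^{2\kappa}$ and integrating, we obtain
\[
(T+|\omega|^{-1})^{2\kappa}\|w(T)\|^2+\|\tau^\kappa\nabla w\|_{(T)}^2
\le C|\omega|^{-1}M^2+C[w]_T^2 .
\]
These two inequalities, Gronwall's lemma and \eqref{E0} imply
\begin{equation}\label{Q}
\sup_{t\le T_0}\tau^{2\kappa}\|w\|^2+\|\tau^\kappa\nabla w\|_{(T_0)}^2
\le Q:=|\omega|^{-1}e^{CM^2}.
\end{equation}
No constant so far depends on $c_*$. If $c_*$ and $|\omega|$ are small, then
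$Q\le T_0^{\kappa/8}$. In particular $\|w(t)\|\le\frac12t^{-\kappa/2}$ on $[T_0/4,T_0]$.

\emph{Step 3: decay after time $T_0$.}
Let $T\ge T_0$ be such that
\begin{equation}\label{boot}
\|w(t)\|\le t^{-\kappa/2}\qquad(T_0/4\le t\le T).
\end{equation}
Fix $t\in[T_0,T]$. Take a cut-off function $\rho_t$ of time that vanishes before $t/4$, equals
one after $t/2$, and satisfies $|\rho_t'|\le C/t$. We apply \eqref{L0} to $\rho_tw$ with
$f=\rho_t'w$:
\[
\|\rho_t\nabla w\|_{(t)}\le C\log t\,
\Big(t^{-\kappa}(1+[w]_T)+t^{-\kappa/2}\|\rho_t\nabla w\|_{(t)}\Big).
\]
The last term is absorbed because $T_0$ is large. Thus
\begin{equation}\label{dyadic}
\int_{t/2}^t\|\nabla w\|^2ds\le Ct^{-2\kappa}(\log t)^2(1+[w]_T)^2 .
\end{equation}
Use \eqref{Q} on $(0,T_0)$, and use \eqref{boot} and \eqref{dyadic} on dyadic intervals
covering $(T_0,T)$. Since $2\kappa'<3\kappa$, we find
\[
\|\tau^{\kappa'}w\otimes w\|_{(T)}\le CQ+\eps[w]_T .
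\]
Now split $z$ by linearity. We estimate the part driven by the terms containing
$\Xi\otimes w$ and $w\otimes\Xi$ by \eqref{L1}, and the rest by \eqref{L2}. With \eqref{data},
\[
[w]_T\le CQ+\big(C|\alpha||\omega|^{-1/2}+\eps\big)[w]_T .
\]
As $|\alpha||\omega|^{-1/2}\le c_*$ is small, $[w]_T\le CQ$.
Integrate \eqref{E} from $t'$ to $t$, average over $t'\in(t/2,t)$, and use \eqref{dyadic}.
The result is
\begin{equation}\label{decay}
\|w(t)\|^2\le CQ^2t^{-2\kappa}(\log t)^3\qquad(T_0\le t\le T).
\end{equation}
Since $Q\le t^{\kappa/8}$, the right side is at most $\frac14t^{-\kappa}$.
This improves \eqref{boot}. By continuity, \eqref{boot} and \eqref{decay} hold for every
$T\ge T_0$.

By \eqref{smooth} with $U=V+\alpha\Xi$ and $f=\dv G$, and by \eqref{G}, the norm
$\|w(t)\|_{H^1}$ decays at the same rate. Finally
$\|\Xi(t)-\Theta(t)\|_{H^1}=O(1/t)$, which completes the proof.
\end{proof}

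\begin{proof}[Proof of Theorem \ref{start}]
The field $v=u-\varpi E$ satisfies
\[
\partial_tv-\varpi\cR v+\nabla p=\dv(\nabla u-u\otimes u)-\varpi'E,
\]
and $E$ has a compactly supported stream function.
The energy equality, Gronwall's lemma and Lemma \ref{Xprop} give $\|v(m)\|_X\le C(D,m)$.
At time $m$ we have
\[
u(m)=V-\beta H+w_0,\qquad w_0=v(m)+\omega E-W .
\]
By \eqref{Vest}, $\|w_0\|_X$ is bounded independently of $\omega$, and
$|\beta|\le C|\omega|$. For small $|\omega|$, Theorem \ref{stab} therefore applies from time
$m$ on, with $\alpha=-\beta$. Since $\|\Theta(t)-\Theta(t-m)\|_{H^1}=O(1/t)$, this proves
\eqref{main}.

By scaling, $\|\nabla\Theta(t)\|=Ct^{-1/2}$ and
$\|\Theta(t)\|_q=t^{1/q-1/2}\|\Theta(1)\|_q$ for $q>2$.
With Sobolev's embedding this gives the convergence statements and \eqref{rate}, because
$1/2-1/q<\kappa$ in the stated range.
Finally, $u(t)=W+\beta He^{-r^2/4t}+o(1)$ in $L^2$. We have $W\in L^2$, $|W||H|\in L^1$ and
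$\|He^{-r^2/4t}\|^2=\pi\log t+O(1)$. This proves \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Fix $\gamma=3/4$. We may assume that $\varpi=\omega$. This time we freeze the vortex and put
\[
U=V-\beta\chi\Theta(T_0)=W+\beta He^{-r^2/4T_0},\qquad w=u-U .
\]
The field $U$ solves the steady equation up to an error $\dv G$, and
$\|G\|+\|\nabla(U-V)\|\le CT_0^{-1/2}$.
By Lemma \ref{Wlem} and \eqref{circle},
\[
\|U\otimes w\|\le(\eps+C|\omega|\log T_0)\|\nabla w\|=(\eps+Cc_1)\|\nabla w\| .
\]
If $c_1$ is small, the energy equality gives
$\frac d{dt}\|w\|^2+\|\nabla w\|^2\le C/T_0$.
We integrate over $(0,T)$, divide by $T$ and let $T\to\infty$.
The assertion follows with $c=c_1/2$.
\end{proof}

\end{document}
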